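# Irrational α- and δ-invariants of Fano manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Fano manifolds $X$ with finite automorphism group $G$ whose Tian invariant $\alpha_G(X)$ is irrational. The values obtained are dense in $(1,\infty)$. This answers Tian's stabilization question negatively, even in its weakest form. It also disproves the Cheltsov–Shramov rationality conjecture and shows that Birkar's attainment theorem for $\alpha\le 1$ is sharp. We also construct Fano manifolds with irrational stability threshold $\delta$.

## 1. Introduction

We work over $\mathbb C$. Let $X$ be a klt Fano variety and $G\subset \operatorname{Aut}X$ a finite group. Put
$$\operatorname{lct}_N(X,G)=\inf\{\operatorname{lct}(X,\tfrac1N D): D\in|-NK_X|\text{ is $G$-invariant}\},\qquad \alpha_G(X)=\inf_N\operatorname{lct}_N(X,G).$$
We omit $G$ when it is trivial. Each $\operatorname{lct}_N$ is rational or $+\infty$, since log canonical thresholds take finitely many values in a bounded family. For smooth $X$, Demailly proved that $\alpha_G(X)$ is Tian's analytic invariant [CS, Appendix A].

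Tian asked whether this invariant is computed at a finite level ([Ti, Question 1], [JR, Problem 1.1]). Precisely, let $X$ be a Fano manifold and $G$ a maximal compact subgroup of $\operatorname{Aut}X$. Does the level-$N$ analytic invariant $\alpha_{N,G}$ equal $\alpha_G$ for all large $N$? Cheltsov and Shramov conjectured that for every klt Fano variety, $\alpha(X)$ is rational and computed by a divisor [CS, Conjecture 1.12 of the arXiv version].

**Previous results.**

* Cheltsov [Ch] computed $\alpha$ for smooth del Pezzo surfaces. Cheltsov and Wilson [CW] classified those that admit a finite $G$ with $\alpha_G>1$. In degrees 1 and 2 they proved $\alpha_{\operatorname{Aut}X}=\operatorname{lct}_N(X,\operatorname{Aut}X)$ for some $N\le3$.
* Birkar [Bi, Theorem 1.7] proved in every dimension that $\alpha$ is computed by a divisor if $\alpha\le1$. His theorem applies to pairs, hence to finite $G$.
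* Jin and Rubinstein [JR] answered Tian's question positively for toric Fano manifolds.
* Jin [Ji] found a surface with a polarization $L\neq-K$ whose α-invariant is attained only at even levels. He left the Fano case open.
* Liu, Xu and Zhuang [LXZ] proved that the stability threshold $\delta(X)$ of [FO, BJ] is rational if $\delta(X)<(n+1)/n$, where $n=\dim X$.

To my knowledge, no Fano variety with irrational $\alpha$, $\alpha_G$ or $\delta$ was known.

**Theorem A.** *Let $\mathbb K$ be a real quadratic field and $I\subset(1,\infty)$ a nonempty open interval. There is a Fano manifold $X$ such that $G=\operatorname{Aut}X$ is finite and*
$$\alpha_G(X)\in I\cap(\mathbb K\setminus\mathbb Q).$$
*For every $N$, both $\operatorname{lct}_N(X,G)$ and $\alpha_{N,G}(X)$ are strictly larger than $\alpha_G(X)$.*

One example has dimension 2399 and $\alpha_G(X)=11440/(6476+\sqrt{10})$.

**Theorem B.** *For $\mathbb K$ and $I$ as above, there is a Fano variety $Y$ with quotient singularities such that $\alpha(Y)\in I\cap(\mathbb K\setminus\mathbb Q)$.*

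Thus the bound 1 in Birkar's theorem cannot be replaced by any larger constant.

**Theorem C.** *Let $n\ge608$ and $n\equiv3\pmod 5$. There is a smooth Fano double cover $X$ of $\mathbb P^{n-1}\times\mathbb P^1$ with*
$$\delta(X)=\frac{2n^2}{n^2+16\sqrt{10}-24}.$$

Finally, a short argument settles the non-equivariant question left open in [Ji].

**Proposition D.** *Let $X$ be the Fano manifold of complete quadrics in $\mathbb P^9$. Then $\alpha(X)=2/27$, and $\operatorname{lct}_N(X)=\alpha(X)$ if and only if $N$ is even.*

The irrationality comes from a valuation on $\mathbb P^2$ of Nagata type (§3). The main task is to build a smooth Fano variety on which a lift of this valuation is the global minimizer. Our examples have large dimension, and we do not decide rationality for singular del Pezzo surfaces.

## 2. Three lemmas on log canonical pairs

Divisors have real coefficients. We use the following standard facts [Ko, Ka].

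**(F1)** An effective divisor of multiplicity $\le1$ at a smooth point is log canonical (lc) there. Being lc is a convex condition, and it can be checked after a smooth surjective pullback.

**(F2)** *Inversion of adjunction.* Let $\sum H_i$ be a simple normal crossing (snc) divisor on a smooth variety $Y$, and let $Z=\bigcap H_i$. If $\Delta\ge0$ and $(Z,\Delta|_Z)$ is lc, then $(Y,\sum H_i+\Delta)$ is lc near $Z$. The same holds for the exceptional curve of a weighted blow-up of a surface, with the different added.

**(F3)** For a double cover $\pi:X\to P$ branched along $B$, the pair $(X,\pi^*D)$ is lc if and only if $(P,\frac12B+D)$ is lc.

**(F4)** Give local coordinates positive weights. Suppose the initial part of $D\geq 0$ is lc outside the origin and has weighted degree at most the sum of the weights. Then $D$ is lc at the origin. This follows from the weighted blow-up and semicontinuity.

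The first lemma is a variant of the usual product theorem for α-invariants (compare [CS, §2]).

**Lemma 2.1 (taking coefficients).** *Let $Y,S$ be smooth, and let $\Delta\ge0$ be a divisor on $Y\times S$ containing no fibre $\{y\}\times S$. Let $V_i$ be finite-dimensional spaces of sections of line bundles on $S$, and let $c_i\ge0$. Assume that*
$$\Big(S,\ \Delta_y+\sum c_i\operatorname{div}q_i\Big)\ \text{is lc for all }y\in Y\text{ and all }q_i\in V_i\setminus 0.$$
*Let $Q_i\ne0$ be a $V_i$-valued section of a line bundle on $Y$, and let $\mathfrak c_i\subset\mathcal O_Y$ be the ideal generated by its coefficients. If $\Theta\geq0$ and $(Y,\Theta,\prod\mathfrak c_i^{c_i})$ is lc, then $(Y\times S,\ \Theta\times S+\Delta+\sum c_i\operatorname{div}Q_i)$ is lc.*

*Proof.* Take a log resolution $\phi:Y'\to Y$ of $\Theta$ and the ideals, with $\mathfrak c_i\mathcal O_{Y'}=\mathcal O(-N_i)$. Write
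$$K_{Y'}+\Theta'=\phi^*(K_Y+\Theta)+\sum c_iN_i.$$
Near any $y'\in Y'$, the divisor $\Theta'$ is bounded above by the sum of the coordinate hyperplanes of a chart centred at $y'$. On $Y'\times S$, the divisor $\operatorname{div}Q_i-N_i\times S$ is effective. It restricts on $\{y'\}\times S$ to the divisor of a nonzero element of $V_i$. Now apply (F2). ∎

If there is a single $Q$, it is enough that $(Y,\Theta+c\operatorname{div}Q')$ be lc for one nonzero coefficient $Q'$ of $Q$.

**Lemma 2.2 (averaging).** *Let $T=(\mathbb C^*)^r$ act on a smooth variety $Y$, preserving a divisor $\Theta\ge0$. Let $Q_i\ne0$ be regular functions such that $Q_i(t\cdot y)$ is a polynomial in $t_1^\ell,\dots,t_r^\ell$ of total degree $\le n_i$. Let $c_i\geq0$ satisfy $\sum c_in_i\le1$. Let $\mathfrak c(Q_i)$ be the ideal generated by the $T$-homogeneous components of $Q_i$. If $(Y,\Theta,\prod\mathfrak c(Q_i)^{c_i})$ is lc, then so is $(Y,\Theta+\sum c_i\operatorname{div}Q_i)$.*

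*Proof.* A nonzero polynomial of degree $\le n_i$ in the $t_j^\ell$ has multiplicity $\le n_i$ at every point of $T$. Pull back by the smooth action map $Y\times T\to Y$ and apply Lemma 2.1 with $S=T$. ∎

We will combine this with the following observation.

**Balancing.** Suppose $T$ scales $r$ blocks of variables, and $Q$ is invariant under cyclic permutation of the blocks. Let $Q^\flat$ be the product of the $r$ cyclic shifts of one nonzero component of $Q$. Then $Q^\flat\in\mathfrak c(Q)^r$, and $Q^\flat$ has the same degree in every block. To prove that a pair is lc, we may therefore replace $\mathfrak c(Q)^c$ by $\frac cr\operatorname{div}Q^\flat$.

**Lemma 2.3.** *Let $C\subset\mathbb P^2\times\mathbb P^1$ be a smooth surface whose fibres $C_z$ over $\mathbb P^1$ are curves. Let*
$$s\geq0,\qquad 0\le\kappa\le\epsilon,\qquad 2\epsilon+s\le1,\qquad \sigma=1+\kappa-\epsilon .$$
*Suppose $(\mathbb P^2,\kappa C_z+D_0)$ is lc for all $z$ and all effective $D_0$ of degree $s$. Then $(\mathbb P^2\times\mathbb P^1,\epsilon C+D)$ is lc for all effective $D$ of bidegree $(s,\sigma)$.*

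*Proof.* Work at a point $(x,0)$ and put $\Pi=\{z=0\}$. Write $D=\beta\Pi+D'$ with $\Pi\not\subset\operatorname{Supp}D'$. Then $\beta\le\sigma\le1$, and $D_0=D'|_\Pi$ has degree $s$.

If $\beta\le\kappa$, the total multiplicity is at most $2\epsilon+s\le1$. If $C|_\Pi$ has multiplicity $\le1$ at $x$, apply (F2) to $\Pi$.

In the remaining case $\beta>\kappa$ and $C\to\mathbb P^2$ is étale at the point. After passing to an étale neighbourhood of $x$, we may replace $C$ by $\{z=g\}$, where $g$ is a local equation of $C|_\Pi$. Apply Lemma 2.2 to the scaling of $z$, with $\Theta=\beta\Pi$ and with the equations of $C$ and of the components of $D'$. The degree condition is $\epsilon+\sigma-\beta\le1$, which holds.

The ideal $(z,g)^\epsilon$ is no more singular than $(\epsilon-\kappa)\Pi+\kappa\operatorname{div}g$. The ideal attached to a component of $D'$ contains its restriction to $z=0$. So it suffices that
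$$(\beta+\epsilon-\kappa)\Pi+(\kappa C|_\Pi+D_0)\times\mathbb C$$
be lc. This holds because $\beta+\epsilon-\kappa\le1$. ∎

## 3. A valuation on the plane

Fix coprime positive integers $b_1,b_2$ such that $t=b_2/b_1$ lies in $(9,16)$ and $\sqrt t$ is irrational. Put
$$A=b_1+b_2,\qquad\tau=\sqrt{b_1b_2}.$$
Every real quadratic field occurs as $\mathbb Q(\tau)$. Let $o=(1:0:0)\in\mathbb P^2$.

**Proposition 3.1.** *There are local coordinates $u_1,u_2$ at $o$ whose monomial valuation $v$ of weights $(b_1,b_2)$ satisfies $v(h)\le\tau\deg h$ for every nonzero form $h$.*

This is a case of the valuative Nagata conjecture of [DHKRS]. It was proved by Tevelev [Te, Theorem C], building on OpenAI's proof of Nagata's conjecture [OAI]. For completeness we give a proof, using a nodal cubic as in [DHKRS] and monomial degenerations in the spirit of [Du]. See [It] for an account of Nagata's conjecture through Newton–Okounkov bodies.

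*Proof.* Call a finite-dimensional space of holomorphic functions *$M$-good* if, in some local coordinates at some point, each nonzero element has order $\le M$ for the weights $(1,t)$. This says that a jet map is injective. So it passes to subspaces, and it is an open condition on the point, the coordinates and the space. Call a finite subset of $\mathbb Z^2$ *$M$-good* if its Laurent monomials span an $M$-good space. This notion is $GL_2(\mathbb Z)$-invariant.

*Compression.* Suppose the column of a finite set $\Sigma\subset\mathbb Z^2$ over $i$ lies in an interval of length $l(i)$. If $\{(i,j):0\le j\le l(i)\}$ is $M$-good, so is $\Sigma$. Indeed, the span of $\Sigma$ lies in a space with basis $X^iY^{j_0(i)}(Y-1)^j$, where $0\le j\le l(i)$. After substituting $Y=1+\varepsilon Y'$ and rescaling, this basis tends to $X^iY'^j$.

We show that the polynomials of degree $\le n$ are $n\omega$-good, where $\omega=\sqrt t$. Put
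$$N=\lfloor3\omega\rfloor\ge9,\qquad \beta_2=\omega-N/3\in(0,1/3),\qquad \beta_1=3-\beta_2.$$
Let $\phi$ be an irreducible nodal cubic. Choose analytic coordinates $X,Y$ at the node in which the branches are the axes. Give them the rationally independent weights $1/\beta_1,1/\beta_2$.

Write a polynomial of degree $\le n$ as $h=\phi^jg$ with $\phi\nmid g$, and let $r$ be the weighted order of $g$. Then $g$ vanishes to orders at least $\beta_1r$ and $\beta_2r$ on the two branches. Bézout's theorem gives $r\le n-3j$. Since $1/\beta_1+1/\beta_2\ge3$, the exponent $(I,J)$ of the initial monomial of $h$ satisfies
$$\max\Big(\frac{I-J}{\beta_1},\frac{J-I}{\beta_2}\Big)+3\min(I,J)\le n .$$

Weighted rescaling degenerates our space to the span of its initial monomials. Compress in the lattice coordinates $(I-J,J)$. We are reduced to the lattice points of the triangle
$$n\cdot\operatorname{conv}\{(-\beta_2,0),(\beta_1,0),(0,1/3)\},$$
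which has area $n^2/2$. After the shear $(i,j)\mapsto(i+Nj,j)$, it has horizontal width $n\omega$. Compressing columns gives a triangle with horizontal base $n\omega$ and height $n/\omega$. Compressing rows then gives $\{i,j\ge0,\ i+tj\le n\omega\}$, which is $n\omega$-good.

We may translate the point to $o$. The valuation depends only on the $\lceil t\rceil$-jet of the coordinates. For each $n$, the good jets form a nonempty Zariski open subset of the irreducible space of jets. A very general jet works for all $n$. ∎

Let $W_r\subset\mathbb C[u_1,u_2]$ be the span of the $v$-initial forms of polynomials of degree $\le r$. It has dimension $\binom{r+2}2$. It lies in the span of the monomials of weight $\le\tau r$, and there are $r^2/2+O(r)$ of those. Hence
$$\sup_h\frac{v(h)}{\deg h}=\tau,\qquad\text{and the mean weight of }W_r\text{ is }\tfrac23\tau r+O(1).\tag{1}$$

Let $\nu\ge2A$ be a multiple of $b_1b_2$. A plane curve has *type $\nu$* if it is smooth outside $o$ and its $v$-initial form is, up to a scalar, a product of $\nu/(b_1b_2)$ distinct factors $u_1^{b_2}-c\,u_2^{b_1}$ with $c\ne0$. Its multiplicity at $o$ is $\nu/b_2$. If $d\ge\nu$, a general form $h$ of degree $d$ with $v(h)\ge\nu$ defines such a curve. Indeed, all initial forms of weight $\nu$ occur, and $o$ is the only base point.

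**Lemma 3.2.** *Let $\Gamma$ have type $\nu$, let $0\le s\le1/4$, and put $\kappa=(A-s\tau)/\nu$. Then $(\mathbb P^2,\kappa\Gamma+D)$ is lc for all effective $D$ of degree $s$. Moreover, every automorphism of $\mathbb P^2$ preserving $\Gamma$ preserves $v$.*

*Proof.* Away from $o$, use (F1). Let $E$ be the exceptional curve of the weighted blow-up defining $v$. Its coefficient in the crepant pullback is $1-A+\kappa\nu+v(D)\le1$.

The different on $E$ has coefficients $1-1/b_1$ and $1-1/b_2$ at two points. The strict transform of $\Gamma$ meets $E$ transversally at other points, with coefficient $\kappa\le1/2$. The strict transform of $D$ has degree $v(D)/\tau^2\le s/\tau\le1/b_2$ on $E$. So (F2) applies.

For $s=0$ all coefficients on $E$ are less than 1, so the blown-up pair is plt. Thus $E$ is the only lc place of $(\mathbb P^2,\frac A\nu\Gamma)$. This proves the last assertion. ∎

## 4. Proof of Theorem A

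### 4.1. Parameters

Choose positive integers $m\ge3$, $a$, $k$, $e<k$ and $\nu$. Put
$$c=2m-3a,\qquad d=2(3k-e),\qquad \ell=\frac{ad}m,\qquad\lambda=\frac ek,\qquad\rho=\frac{c+a\lambda}m.$$
We require that $c>0$, that $\ell\ge4$ is an integer, that $b_1b_2\mid\nu$, and that $2mA\le\nu\le d$. Define
$$\alpha=\frac{\dfrac12+\dfrac A\nu+\dfrac{2(m-1)}\ell+\dfrac{3(k-1)}d}{\rho\Big(1+\dfrac{m-1}\ell\Big)+\lambda\Big(\dfrac\tau\nu+\dfrac{k-1}d\Big)}\ \in\ \mathbb Q(\tau)\setminus\mathbb Q.\tag{2}$$
Next put
$$s=\alpha\lambda,\qquad\sigma=\alpha\rho,\qquad\kappa=\frac{A-s\tau}\nu,\qquad\eta=\frac{2-\sigma}\ell,\qquad\theta=\frac{3-s}d,$$
$$\epsilon=1-\sigma+\kappa,\qquad\gamma=\epsilon+(m-1)\eta .$$
Equation (2) is equivalent to
$$\gamma+(k-1)\theta=\tfrac12.\tag{3}$$
Call the parameters *admissible* if
$$s\le\tfrac14,\qquad\sigma<1,\qquad\sigma+4\eta\le1,\qquad\theta\le\gamma,\qquad m\gamma+m\sigma/\ell\le1.\tag{4}$$
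These conditions imply $0<\kappa\le\epsilon\le1/3$ and $m\kappa\le1/2$.

**Lemma 4.1.** *Admissible parameters give a set of values $\alpha$ that is dense in $(1,\infty)$. This remains true if we require $k$ odd and $\ell$ even.*

*Proof.* Take a fraction $m_0/c_0>1$ with $m_0$ odd. Set $m=3m_0$ and $a=2m_0-c_0$, so that $c=3c_0$. Let $1/\lambda$ be a large odd integer. Let $e$ be an odd multiple of $m$, let $k=e/\lambda$, and let $\nu$ be the largest multiple of $b_1b_2$ not exceeding $d$.

As $e\to\infty$, we have $\kappa,\eta,\theta\to0$ and
$$\alpha\to\alpha_\lambda=\frac{6-\lambda}{2(3-\lambda)\rho+\lambda}.$$
By (3), both $\gamma$ and $1-\sigma$ tend to $(\alpha_\lambda-1)\lambda/(6-2\lambda)$. As $\lambda\to0$, we have $\alpha_\lambda\to m_0/c_0>1$, so this limit is positive and small. Thus (4) holds if we first take $\lambda$ small and then $e$ large. ∎

The example in the introduction comes from the admissible choice
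$$(b_1,b_2)=(1,10),\qquad (m,a,k,e,\nu)=(4,2,240,30,1380).$$

From now on, fix admissible parameters.

### 4.2. One block

Let $x\in\mathbb C^3$ and $y=(y_1,\dots,y_m)$, where $y_j=(r_j,z_j)\in\mathbb C^2$. The group $K=\mu_\ell^m\rtimes\mathbb Z/m$ scales the $y_j$ and permutes them cyclically. Let $p_j\in\mathbb P^{2m-1}$ be the point where only $r_j$ is nonzero, and put $O=\{p_1,\dots,p_m\}$.

Let $f(x,y)$ be general among the $K$-invariant forms of bidegree $(d,m\ell)$ with $v(f(\cdot,p_1))\ge\nu$. Decompose $f$ according to its degrees in $y_1,\dots,y_m$. Let $g(x,y_1)$ be the component of degree $m\ell$ in $y_1$. For $j\ge2$, let $h_j(x,y_1,y_j)$ be the component of degrees $((m-1)\ell,\ell)$ in $(y_1,y_j)$.

**Lemma 4.2.**

1. *The hypersurfaces $\{f=0\}\subset\mathbb P^2\times\mathbb P^{2m-1}$ and $C=\{g=0\}\subset\mathbb P^2\times\mathbb P^1$ are smooth.*
2. *The curve $\Gamma=\{f(\cdot,p_1)=0\}$ has type $\nu$. For $y\notin O$, the form $f(\cdot,y)$ has multiplicity $\le m$ at every point of $\mathbb P^2$.*
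3. *For all $x\ne0$ and $y_1\ne0$, the binary form $h_j(x,y_1,\cdot)$ is nonzero and its roots have multiplicity $\le4$.*

*Proof.* Our linear system contains $h(x)\sum r_j^{m\ell}$ whenever $v(h)\ge\nu$. It also contains $h(x)\psi(y)$ for every $h$ of degree $d$ and every invariant $\psi$ of degree $m\ell$ vanishing at $p_1$.

For $y\notin O$, some such $\psi$ is nonzero at $y$. To get one, take a general linear combination of the $\ell$-th powers of the coordinates other than $r_1$, and multiply its cyclic shifts. Hence the base locus is $\{o\}\times O$.

If $h(o)\ne0$, the member $h(x)\sum z_jr_j^{m\ell-1}$ is smooth at the base points. So is its restriction to $y_2=\dots=y_m=0$. Bertini's theorem gives part 1.

The form $f(\cdot,p_1)$ is general subject to $v\ge\nu$, so $\Gamma$ has type $\nu$. For $y\notin O$, multiplicity $>m$ at a given $x$ imposes $\binom{m+2}2>2m+1$ conditions on $f$. The pairs $(x,y)$ form a variety of dimension $2m+1$. This proves part 2.

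Since $m\ge3$, the cyclic shifts of $h_j$ have distinct multidegrees. So $h_j$ can be prescribed arbitrarily. Vanishing to order 5 in $y_j$ imposes five conditions at each point of the fourfold $\mathbb P^2\times\mathbb P^1\times\mathbb P^1$. This proves part 3. ∎

Put $U=\mathbb C^3\times(\mathbb C^{2m}\setminus0)$ and $U^*=U\cap\{x\ne0\}$.

**Proposition 4.3.** *Let $D$ be a positive multiple of the divisor of a bihomogeneous $K$-invariant polynomial. Suppose $D$ has bidegree $(s,m\sigma)$. Then $(U^*,\gamma\operatorname{div}f+D)$ and $(U,\theta\operatorname{div}f+D)$ are lc.*

*Proof.* For the first pair, by symmetry we may work where $y_1\ne0$. Apply Lemma 2.2 to the torus scaling $y_1,\dots,y_m$. The degree condition is the last inequality in (4).

The ideal $\mathfrak c(f)$ contains $g,h_2,\dots,h_m$, and $\gamma=\epsilon+(m-1)\eta$. After balancing, it is therefore enough to show that
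$$\epsilon\operatorname{div}g+\eta\sum_{j\ge2}\operatorname{div}h_j+D^\flat$$
is lc. Here $D^\flat$ has degree $s$ in $x$ and degree $\sigma$ in each $y_j$.

Eliminate $y_m,\dots,y_2$ in turn by Lemma 2.1, with $S=\mathbb C^2$ and $\Delta=\eta\operatorname{div}h_j$. On each fibre, the divisor to be tested consists of lines through the origin. Each line has coefficient at most $4\eta+\sigma\le1$. The sum of the coefficients is $\eta\ell+\sigma=2$. So this divisor is lc.

We are left with $(\mathbb P^2\times\mathbb P^1,\epsilon C+D_1)$, where $D_1$ has bidegree $(s,\sigma)$. Lemma 2.3 applies to this pair. Its hypothesis holds for the fibre $\Gamma$ by Lemma 3.2. It holds for all other fibres because $m\kappa+s\le1$.

For the second pair, blow up $\{x=0\}$. The result is a line bundle over $\mathbb P^2\times(\mathbb C^{2m}\setminus0)$, whose zero section has coefficient $\theta d+s-2=1$. The rest of the boundary is pulled back from the base. There it is lc by the first part, since $\theta\le\gamma$. ∎

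### 4.3. The manifold

Take $k$ copies $(x^{(i)},y^{(i)})$ of the variables. Let $\Omega\subset U^k$ be the open set where some $x^{(i)}$ is nonzero. Let $P$ be the quotient of $\Omega$ by $(\mathbb C^*)^{k+1}$, acting by
$$(x^{(i)},y^{(i)})\mapsto(t_0t_i^{-a}x^{(i)},\ t_iy^{(i)}).$$
Then $P$ is a toric $\mathbb P^{3k-1}$-bundle over $(\mathbb P^{2m-1})^k$. The coordinates $y^{(i)}$ have class $H_i$, and the coordinates $x^{(i)}$ have class $\xi-aH_i$. The nef cone is generated by $\xi,H_1,\dots,H_k$, and $-K_P=3k\xi+c\sum H_i$.

Put
$$f_i=f(x^{(i)},y^{(i)}),\qquad F=f_1+\dots+f_k,\qquad B=\{F=0\}\in|d\xi|.$$
By Lemma 4.2 and Euler's formula, $df_i\ne0$ wherever $x^{(i)}\ne0$. So $B$ is smooth.

Let $\pi:X\to P$ be the double cover $w^2=F$, with covering involution $\iota$. Then
$$-K_X=\pi^*L,\qquad L=e\xi+c\sum H_i,$$
so $X$ is a Fano manifold.

The group $\tilde G=(\mu_d\times K)^k\rtimes\mathbb Z/k$ acts on $\Omega$ and fixes $F$. Here $\mu_d$ scales $x^{(i)}$. Let $\tilde G$ fix $w$, and let $G_0\subset\operatorname{Aut}X$ be the group generated by $\tilde G$ and $\iota$.

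### 4.4. The lower bound $\alpha_{G_0}(X)\ge\alpha$

By (F1) and (F3), we must show that
$$\Big(\Omega,\ \tfrac12\operatorname{div}F+\tfrac\alpha N\operatorname{div}Q\Big)$$
is lc for every nonzero $\tilde G$-semi-invariant $Q\in H^0(P,NL)$. Replacing $Q$ by a power, we may assume it is invariant. By symmetry, we may work on $U^*\times U^{k-1}$.

Apply Lemma 2.2 to the torus scaling the $x^{(i)}$, with $d$ in place of $\ell$. The degree condition holds because
$$\frac12+\frac{\alpha e}d=\frac12+\frac s{2(3-\lambda)}\le1 .$$
We have $\mathfrak c(F)=(f_1,\dots,f_k)$. By (3) and balancing, it is enough to show that
$$\gamma\operatorname{div}f_1+\theta\sum_{i\ge2}\operatorname{div}f_i+\frac\alpha{Nk}\operatorname{div}Q^\flat$$
is lc.

The polynomial $Q^\flat$ is $K^k$-invariant. In each $(x^{(i)},y^{(i)})$, the last summand has bidegree $(\alpha\lambda,\alpha(c+a\lambda))=(s,m\sigma)$. Eliminate the $k-1$ factors $U$ by Lemma 2.1 and the second assertion of Proposition 4.3. The remaining pair on $U^*$ is lc by the first assertion.

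### 4.5. Automorphisms

Let $\Sigma\subset PGL_3\times PGL_{2m}$ be the stabilizer of $\{f=0\}$. It acts faithfully on this smooth variety, whose canonical class is ample. So $\Sigma$ is finite.

By Lemma 4.2, the set $\{o\}\times O$ is exactly the locus where a fibre over $\mathbb P^{2m-1}$ has multiplicity $>m$. Hence $\Sigma$ preserves $o$, $O$ and $\Gamma$. By Lemma 3.2 it preserves $v$. It also permutes the hyperplanes $\{z_j=0\}$, since these are the tangent hyperplanes to $\{f(o,\cdot)=0\}$ at the points $p_j$.

The bundle $L$ is very ample, and $H^0(P,L-\frac d2\xi)=0$. So $\pi$ is the anticanonical map, and $\operatorname{Aut}X/\langle\iota\rangle$ embeds in $\operatorname{Aut}(P,B)$.

An automorphism of $P$ permutes the generators of the nef cone. It fixes $\xi$, the only generator with nonzero $2m$-th power. It therefore permutes the systems $|H_i|$ and $|\xi-aH_i|$, which are spanned by the coordinates $y^{(i)}$ and $x^{(i)}$. So it is induced by a permutation of the blocks and by elements of $GL_3\times GL_{2m}$ in each block.

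If the automorphism preserves $B$, these elements all multiply $f$ by the same constant. In particular, their classes lie in $\Sigma$. These classes and the permutation determine the automorphism up to $\mu_d^k$. Thus $G=\operatorname{Aut}X$ is finite.

### 4.6. The upper bound $\alpha_G(X)\le\alpha$

By (1), there are forms $h$ with $v(h)/\deg h$ arbitrarily close to $\tau$. Multiplying the $\Sigma$-translates of $h$ does not change this ratio. So we may assume $\{h=0\}$ is $\Sigma$-invariant. By §4.5, the divisor
$$D_h=\frac\lambda{\deg h}\sum_i\operatorname{div}h(x^{(i)})+\rho\sum_{i,j}\operatorname{div}z_j^{(i)}\ \sim_{\mathbb Q}\ L$$
is invariant under $\operatorname{Aut}(P,B)$.

Define a monomial valuation $\hat v$ on $\Omega$ by the following weights:

* $b_1/\nu$ and $b_2/\nu$ on $u_1$ and $u_2$, regarded as functions of $[x^{(1)}]$;
* $1$ on $z_1^{(1)}$;
* $1/\ell$ on the coordinates of $y_j^{(1)}$, for $j\ge2$;
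* $1/d$ on the coordinates of $x^{(i)}$, for $i\ge2$.

Every term of $f-r_1^{m\ell}f(x,p_1)$ is divisible by $z_1$ or has degree $\ge\ell$ in $y_2,\dots,y_m$. Hence $\hat v(F)\ge1$. So the log discrepancy of $\hat v$ for $(\Omega,\frac12\operatorname{div}F)$ is at most the numerator of (2). On the other hand,
$$\hat v(D_h)=\rho\Big(1+\frac{m-1}\ell\Big)+\lambda\Big(\frac{v(h)}{\nu\deg h}+\frac{k-1}d\Big),$$
which tends to the denominator of (2). Together with §4.4, this gives
$$\alpha_{G_0}(X)=\alpha_G(X)=\alpha .$$

### 4.7. Finite levels

Since $\alpha$ is irrational, $\operatorname{lct}_N(X,G)>\alpha$ for all $N$.

Fix a $G$-invariant Hermitian metric on $-K_X$. Tian's $\alpha_{N,G}$ is the supremum of the $\beta$ for which $\int_X e^{-\beta\varphi}$ is uniformly bounded over the $G$-invariant potentials $\varphi=\frac1N\log\sum|s_i|^2$ with $\sup\varphi=0$. Here $(s_i)$ is a basis of $H^0(-NK_X)$.

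For such a $\varphi$, some $s_i$ satisfies $1/h^0(-NK_X)\le\sup|s_i|^2\le1$. Invariance gives
$$\varphi\ge\frac1{N|G|}\log\Big|\prod_{g\in G}g^*s_i\Big|^2 .$$
These products lie in a fixed compact set of nonzero invariant sections. By [DK, Theorem 0.2], for exponents below the log canonical threshold the corresponding integrals are locally uniformly bounded. Hence $\alpha_{N,G}\ge\operatorname{lct}_{N|G|}(X,G)>\alpha$.

With Lemma 4.1, this proves Theorem A. ∎

## 5. Proof of Theorem B

Take $(X,G_0)$ as in §4, with $\alpha\in I$, $k$ odd and $\ell$ even.

The only nontrivial element of $G_0$ that fixes a divisor pointwise is $\iota$. To see this, note that the eigenspaces of elements of $K$ have even dimension. So an element acting nontrivially on $(\mathbb P^{2m-1})^k$ has fixed locus of codimension $\ge2$. An element acting trivially there acts on the fibres of $P$ with eigenspaces of dimensions divisible by 3.

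The rational function
$$w^{-k}\prod_i\Big((x_0^{(i)})^{d/2}\prod_j(r_j^{(i)})^{\ell/2}\Big)$$
on $X$ transforms by a character $\chi:G_0\to\{\pm1\}$, and $\chi(\iota)=-1$.

Take a second such triple $(X',G_0',\chi')$ with $\alpha_{G_0'}(X')\ge2\alpha$. Put
$$H=\{(g,g')\in G_0\times G_0':\chi(g)=\chi'(g')\},\qquad Y=(X\times X')/H .$$
The group $H$ contains neither $(\iota,1)$ nor $(1,\iota')$, so it acts freely in codimension one. Thus $Y$ is a Fano variety with quotient singularities, and $\alpha(Y)=\alpha_H(X\times X')$. Divisors of the form $D\times X'+X\times D'$ show that $\alpha(Y)\le\alpha$.

For the converse, let $K'=\ker\chi'$. Adding to a $K'$-invariant divisor its translate by $\iota'$ shows that $\alpha_{K'}(X')\ge\frac12\alpha_{G_0'}(X')\ge\alpha$.

An $H$-invariant section of $-NK_{X\times X'}$ lies in $H^0(-NK_X)\otimes H^0(-NK_{X'})^{K'}$. Its coefficients span a $G_0$-invariant subspace of $H^0(-NK_X)$. Let $\mathfrak c$ be the ideal they generate. Then $\mathfrak c^{|G_0|}$ contains the product of the $G_0$-translates of a nonzero coefficient, so $(X,\mathfrak c^{\alpha/N})$ is lc. Lemma 2.1 now gives $\alpha(Y)\ge\alpha$. ∎

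## 6. Proof of Theorem C

Recall from [BJ] that $\delta(X)=\inf_EA_X(E)/S(E)$. Here $E$ runs over the prime divisors over $X$, and $A_X$ is the log discrepancy. The number $S(E)$ is the limit, as $M\to\infty$, of $\frac1M$ times the mean of $\operatorname{ord}_E$ on a basis of $H^0(-MK_X)$ adapted to the filtration by $\operatorname{ord}_E$. Following [AZ], we use the fact that any two filtrations of a finite-dimensional space have a common adapted basis.

### 6.1. The manifold

Take $(b_1,b_2)=(1,10)$, so that $\tau=\sqrt{10}$. Let $d=2(n-8)$, which is a multiple of 10. Let $f_0(x_0,x_1,x_2)$ define a curve of degree $d$ and type $d$. Put
$$F_0=f_0+x_3^d+\dots+x_{n-1}^d,\qquad F=F_0+zF_1+z^2F_2,$$
where $F_1,F_2$ are general forms of degree $d$ on $\mathbb P^{n-1}$.

The hypersurface $\{F_0=0\}$ is singular only at $\hat o=(1:0:\dots:0)$. Rescaling $z$, we may assume $F_1(\hat o)=1$. By Bertini's theorem, $F$ defines a smooth divisor $B\subset\mathbb P^{n-1}\times\mathbb P^1$ of bidegree $(d,2)$. Its fibres over $z\ne0$ have at worst nodes, because a worse singularity at a given point imposes $n+1$ conditions.

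The double cover $X=\{w^2=F\}$ is smooth, and $-K_X$ is the pullback of $\mathcal O(8,1)$. Let $p\in X$ be the point over $(\hat o,0)$.

On any product of standard affine charts, let $V_M$ be the space of functions $Q_0+wQ_1$, where each $Q_i$ has degree $\le8M$ in $x$ and degree $\le M$ in $z$. Then
$$H^0(-MK_X)\subset V_M\subset H^0(-(M+d)K_X).$$
For a basis of $V_M$, put
$$D_M=\frac1{M\dim V_M}\sum_{Q\text{ in the basis}}\operatorname{div}Q .$$
Suppose the centre of $E$ meets the chart and the bases are adapted to $\operatorname{ord}_E$. Then the inclusions above give $\operatorname{ord}_E(D_M)\to S(E)$.

### 6.2. A norm estimate

**Lemma 6.1.** *Let $\Psi(u_1,u_2,x_3,\dots,x_{n-1},z)$ be a polynomial whose restriction $\bar\Psi$ to the $u$-plane is not a square. Let $\pi:Z=\{w^2=\Psi\}\to\mathbb C^n$ be the double cover, assumed smooth, and put $\Pi=\{z=0\}$. For each $r$, let $R_r\subset\mathbb C[u_1,u_2]$ be a space of dimension $\binom{r+2}2$ consisting of polynomials of degree $\le\tau r$. Form $D_M$ from a basis of*
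$$\bigoplus_{0\le j\le M,\ |\beta|\le8M}z^jx^\beta\big(R_{8M-|\beta|}\oplus wR_{8M-|\beta|}\big)\tag{5}$$
*adapted to the filtration by the lexicographically lowest $(j,\beta)$. Then, for $M\gg0$, there is a divisor $\Delta\ge0$ on $\mathbb C^n$ such that*
$$2D_M\le\pi^*(\Pi+\tfrac12\Delta)\qquad\text{and}\qquad(\mathbb C^n,\Pi+\Delta)\text{ is lc at the origin}.$$
*If $\Psi$ and the basis are weighted homogeneous, so is $\Delta$.*

*Proof.* Let a basis element $Q$ have lowest term $z^jx^\beta(h_0+wh_1)$. Counting monomials, the means of $j$, of each $\beta_i$, and of $8M-|\beta|$ over the basis are respectively
$$M/2,\qquad 8M/n,\qquad 24M/n.\tag{6}$$
Write $Q=z^j(Q_0+wQ_1)$. Let $\Delta$ be $4/M$ times the mean of the divisors of the norms $Q_0^2-\Psi Q_1^2$. Then the stated inequality holds.

The lowest term of such a norm is $x^{2\beta}(h_0^2-\bar\Psi h_1^2)$, which is nonzero. Restrict $\Delta$ to $\Pi$, and then successively to $x_3=0,\dots,x_{n-1}=0$. Before each restriction to $x_i=0$, remove that hyperplane from the divisor. By (6), it has coefficient $64/n\le1$.

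We end with a divisor on the $u$-plane of degree at most $192\tau/n+O(1/M)$. This is less than 1 for large $M$, because $192\sqrt{10}<608$. Now apply (F1) and (F2). ∎

By convexity and (F3), we conclude:

$(*)$ *The pair $(Z,2D_M)$ is lc over every point where both $\Pi+\Delta$ and $\Pi+\operatorname{div}\Psi$ are lc.*

### 6.3. Centres other than $p$

Suppose the centre of $E$ contains a point other than $p$. Take the image of that point as the origin, and choose general linear coordinates in the $\mathbb P^{n-1}$-direction. Then $V_M$ has the form (5), with $\Psi=F$ and with $R_r$ the space of all polynomials of degree $\le r$. The plane section $\bar\Psi$ is reduced and nonconstant, so it is not a square.

The fibre of $B$ is at worst nodal at the origin. So $\Pi+B$ is lc there, by (F2). Choose the basis to be adapted to $\operatorname{ord}_E$ as well. Then $(*)$ gives $A_X(E)\ge2\operatorname{ord}_E(D_M)$. In the limit, $A_X(E)\ge2S(E)$.

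### 6.4. The point $p$

The functions $u_1,u_2,x_3,\dots,x_{n-1},w$ are local coordinates at $p$. Let $\hat v$ be the monomial valuation with weights $(1,10,1,\dots,1,d/2)$. Then
$$A_X(\hat v)=11+(n-3)+(n-8)=2n.$$
The function $z$ has weight $d$ and initial form $w^2-\operatorname{in}f_0-\sum x_i^d$. So the graded space of $V_M$ is (5), with $R_r=W_r$ and
$$\Psi=z+\operatorname{in}f_0+\sum x_i^d .$$
Indeed, the summands of (5) are spanned by initial forms, they are independent, and they have the right total dimension. By (1) and (6),
$$S(\hat v)=\frac d2+\frac{8(n-3)}n+\frac23\tau\cdot\frac{24}n=n+\frac{16\tau-24}n .$$
So $\delta_0=A_X(\hat v)/S(\hat v)$ is the number in Theorem C, and $\delta_0<2$.

Now let $E$ have centre $p$. Refine the $\hat v$-filtration of $V_M$ by the lexicographic filtration on its graded pieces. Choose a basis adapted both to this refinement and to $\operatorname{ord}_E$. Its initial forms give a homogeneous basis as in Lemma 6.1.

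By homogeneity, $\Pi+\Delta$ is lc everywhere. The divisor $\Pi+\operatorname{div}\Psi$ is snc outside the origin, because $\operatorname{in}f_0+\sum x_i^d$ has an isolated singularity. By $(*)$, the initial part of $2D_M$ is lc outside the origin of $Z\cong\mathbb C^n$.

Fix $0<\delta'<\delta_0$. Since $\hat v(D_M)\to S(\hat v)$, we have $\delta'\hat v(D_M)\le A_X(\hat v)$ for large $M$. By (F4), the pair $(X,\delta'D_M)$ is lc at $p$. In the limit, $A_X(E)\ge\delta'S(E)$.

Letting $\delta'\to\delta_0$ and using §6.3, we obtain $\delta(X)=\delta_0$. ∎

The minimizer $\hat v$ is divisorial. The associated graded ring of the anticanonical ring is not finitely generated, since otherwise $S(\hat v)$ would be rational.

## 7. Proof of Proposition D

We use the standard description of complete quadrics [DP]. The prime divisors stable under a Borel subgroup of $SL_{10}$ are the snc boundary divisors $E_1,\dots,E_9$ and the divisors $H_1,\dots,H_9$ defined by the leading principal minors. The classes $E_i$ form a basis of $\operatorname{Pic}(X)_{\mathbb Q}$. With $H_0=H_{10}=0$, we have
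$$E_i\sim2H_i-H_{i-1}-H_{i+1},\qquad -K_X\sim\sum E_i+\sum H_i\sim_{\mathbb Q}\sum\Big(1+\frac{i(10-i)}2\Big)E_i .$$

The unique closed orbit $Z=\bigcap E_i$ is the flag variety, and $H_i|_Z$ is twice a Schubert divisor. The sum of the Schubert divisors is lc, by the canonical bundle formula for the Bott–Samelson resolution [BK, §2.2]. By (F2), the pair $(X,\sum E_i+\frac12\sum H_i)$ is lc near $Z$. It is then lc everywhere, because a nonempty non-lc locus would contain a Borel-fixed point, and all such points lie in $Z$.

By semicontinuity and the Borel fixed point theorem, $\operatorname{lct}_N(X)$ is computed by a divisor
$$D=\sum a_iE_i+\sum c_iH_i\in|-NK_X|.$$
Each $H_j$ is a positive combination of the $E_i$, and $E_i$ has coefficient $i(10-i)/10$ in $H_i$. Hence
$$a_i+c_i\frac{i(10-i)}{10}\le N\Big(1+\frac{i(10-i)}2\Big).$$
This gives $a_i\le\lfloor27N/2\rfloor$ and $2c_i\le110N/9<13N$. Therefore
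$$\operatorname{lct}_N(X)\ge \frac{N}{\lfloor27N/2\rfloor}.$$
For odd $N$, this exceeds $2/27$. For even $N$, the divisor $N\sum(1+\frac{i(10-i)}2)E_i$ attains $2/27$. ∎
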